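\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\def\cB{\mathcal{B}}
\def\cE{\mathcal{E}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cQ{\mathcal{Q}}
\def\Pr{\mathbb{P}}
\def\Ex{\mathbb{E}}
\def\Z{\mathbb{Z}}
\def\eps{\varepsilon}
\def\tO{\tilde O}
\newcommand{\md}{\,\mathrm{d}}
\newcommand{\ssum}{\sideset{}{^*}\sum}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[The critical window for two-neighbour bootstrap percolation]{Locating the critical window for two-neighbour bootstrap percolation in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
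In two-neighbour bootstrap percolation on $[n]^2$, each site is initially infected with probability $p$, and a site with two infected neighbours becomes infected. The first term of the critical probability was found by Holroyd, the order of the second by Gravner and Holroyd and by Hartarsky and Morris, and its constant by Hartarsky and Teixeira.

We find every term that is larger than the width of the critical window, showing that
\[p_c\big([n]^2,2\big)=\frac{\pi^2}{18\log n}-\frac{\mu_2}{(\log n)^{3/2}}+\frac{\mu_3}{(\log n)^{7/4}}+\frac{\mu_4\log\log n+O(1)}{(\log n)^2}\]
for explicit constants $\mu_2,\mu_3,\mu_4>0$. We also prove that the probability of percolation has a Gumbel profile inside the window. The proof is based on an exact linear recursion for the growth of a droplet.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper concerns the location of the phase transition in two-neighbour bootstrap percolation on the grid $[n]^2$. We will determine the critical probability, with explicit constants, up to an error of the same order as the width of the critical window, and we will find the limiting probability of percolation throughout that window.

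Bootstrap percolation goes back to Chalupa, Leath and Reich~\cite{CLR}. In the two-neighbour process one starts from a set $A\subset\Z^2$ of infected sites, and repeatedly infects every site with at least two infected neighbours. The sites that are ever infected form the \emph{closure} $[A]$. Under $\Pr_p$, each site lies in $A$ independently with probability $p$. A rectangle $R$ is \emph{internally filled} if $[A\cap R]=R$. We write $I(R)=I_p(R)$ for the probability of this event, and define the \emph{critical probability} by
\[p_c\big([n]^2,2\big):=\inf\big\{p : I_p([n]^2)\ge1/2\big\}.\]

Aizenman and Lebowitz~\cite{AL} showed that $p_c([n]^2,2)$ has order $1/\log n$, and Holroyd~\cite{Hol} that it is asymptotic to $\pi^2/(18\log n)$. The second term is negative and of order $(\log n)^{-3/2}$. Here the upper bound on $p_c$ is due to Gravner and Holroyd~\cite{GH08}, and the lower bound to Hartarsky and Morris~\cite{HM}, who sharpened a result of Gravner, Holroyd and Morris~\cite{GHM}. The most precise estimate to date is that of Hartarsky and Teixeira~\cite[Theorem~1.3]{HT}. It is stated for the infection time of the origin; in terms of $p_c$ it reads
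\begin{equation}\label{eq:HT}
p_c\big([n]^2,2\big)=\frac{\pi^2}{18\log n}-\frac{\mu}{(\log n)^{3/2}}+O\bigg(\frac{(\log\log n)^2}{(\log n)^{5/3}}\bigg)
\end{equation}
for an explicit $\mu>0$, which confirms~\cite[Conjecture~7.1]{HM}. They give full details for the closely related Frob\"ose model, and for the upper bound in~\eqref{eq:HT}. The order of the third term was left open.

To state our main theorem, set $\lambda_1:=\pi^2/18$ and\footnote{The numerical value $7.0545$ given for the second constant in the arXiv version of~\cite[Theorem~1.3]{HT} agrees with $2\lambda_2$, the coefficient in~\eqref{eq:rho}, rather than with $\lambda_2$. We use no results from~\cite{HT}.}
\begin{align*}
\lambda_2&:=\sqrt{2+\sqrt2}\int_0^1\frac{\sqrt{3-t}}{1-t+t^2}\md t\approx3.5273,\\
\lambda_3&:=\frac1{\sqrt8\,(2+\sqrt2)^{1/4}}\int_0^1\bigg(\frac{4-t+t^2}{t(1-t)(1-t+t^2)\sqrt{3-t}}\bigg)^{1/2}\md t\approx1.376,\\
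\lambda_4&:=\frac{606+97\sqrt2}{384}\approx1.935.
\end{align*}

\begin{thm}\label{thm:main}
As $n\to\infty$,
\[p_c\big([n]^2,2\big)=\frac{\lambda_1}{\log n}-\frac{\lambda_1^{1/2}\lambda_2}{(\log n)^{3/2}}+\frac{\lambda_1^{3/4}\lambda_3}{(\log n)^{7/4}}+\frac{\lambda_1\lambda_4\log\log n+O(1)}{(\log n)^2}.\]
\end{thm}

Our second theorem shows that the next term depends on the choice of the level $1/2$ in the definition of $p_c$. Thus Theorem~\ref{thm:main} contains all of the terms that do not.

\begin{thm}\label{thm:window}
Fix $s\in\mathbb R$, and let $p=p_c([n]^2,2)+s/(\log n)^2$. Then, as $n\to\infty$,
\[I_p\big([n]^2\big)\to1-2^{-\exp(36s/\pi^2)}.\]
\end{thm}

Balogh and Bollob\'as~\cite{BB} showed that the window has width at most $(\log n)^{-2+o(1)}$, and Gravner and Holroyd~\cite{GH08} found the order of its width when $n$, rather than $p$, is varied.

We use several ideas from earlier work. The function $g$ below, and the principle that droplets stay close to square, are from~\cite{Hol}. Growth from a single site was studied by Gravner and Holroyd~\cite{GH09}, and the empty buffers around a droplet are central to~\cite{HM}. The strategy of first solving a local model, and then showing that it governs the true one, is that of~\cite{HT}, where the constant $2+\sqrt2$ was also found. However, the comparison in~\cite{HT} loses a factor $\exp(\log^C(1/p))$, whereas we may lose only a constant. The main new ingredient is an exact scalar recursion, which replaces both the hierarchies of~\cite{Hol,GHM,HM} and the Markov chain of~\cite{HT}.

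Section~\ref{sec:outline} outlines the argument, and Section~\ref{sec:tools} collects notation and elementary estimates. In Section~\ref{sec:key} we derive the recursion and state the key lemmas about it, whose proofs are calculations and are given in the Appendix. In Section~\ref{sec:growth} we apply them to the growth and merging of droplets. The theorems are deduced in Section~\ref{sec:proof}, and Section~\ref{sec:open} contains some open problems.

\section{An outline of the proof}\label{sec:outline}

The main task is to find the density of large droplets up to a constant factor. It is
\begin{equation}\label{eq:rho}
\rho=\rho(p):=p^{2\lambda_4}\exp\bigg(-\frac{2\lambda_1}{p}+\frac{2\lambda_2}{p^{1/2}}-\frac{2\lambda_3}{p^{1/4}}\bigg).
\end{equation}
If $R$ is a rectangle of width $a$ and height $b$, write $\phi(R):=a+b$. For a finite set $Q\subset\Z^2$, let $\cE_\ell(Q)$ be the event that $Q$ contains an internally filled rectangle $R$ with $\phi(R)\ge\ell$.

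\begin{thm}\label{thm:droplet}
There is a constant $C$ such that, if $p$ is sufficiently small and $\ell\ge p^{-1}\log(1/p)$, then
\[\Pr_p\big(\cE_\ell(Q)\big)\le C|Q|\rho\]
for every finite set $Q$. If $Q$ is a square of side length between $10\ell$ and $p^{-2}$, then also
\[\Pr_p\big(\cE_\ell(Q)\big)\ge|Q|\rho/C.\]
\end{thm}

We first allow a rectangle to absorb at most $r$ infected sites at a time, where $r$ is a constant. Let $P(S,T)$ be the probability that $S$ can grow to $T$ in this way. Growth inside a given rectangle stops at exactly one place, and M\"obius inversion of this fact gives
\[f(S)=\sum_TP(S,T)\,\cL f(T)\]
for an explicit difference operator $\cL$ and any test function $f$. The coefficients of $\cL$ have both signs, but $P\ge0$, so we can estimate $P$ by finding approximate solutions of $\cL f=0$.

The following heuristic explains our choice of $f$. When the sides of the droplet have length of order $1/p$, it grows in horizontal and vertical runs of length about $p^{-1/2}$. The freedom to choose these runs gives the second term in~\eqref{eq:rho}, as in~\cite{GH08,HT}. The difference between the width and the height thus performs a random walk, and it is penalised quadratically for being large. This is a harmonic oscillator. Its ground state has width $p^{-5/8}$, and its ground state energy gives the third term. The next correction contributes a constant on each of roughly $\log(1/p)$ scales, which gives the power of $p$, and later corrections are summable over the scales. Our test function is the corresponding WKB approximation.

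To control the errors we add a small correction to this function, obtaining a function $\psi_+$ with $\cL\psi_+\ge0$ for rectangles of every shape. Its main factor is strictly submultiplicative when two rectangles merge. An induction then shows that merges of two droplets, each with more than $r$ sites, change the answer by only a constant factor. The same estimate bounds the second moment of the number of sites from which a large droplet grows, and so gives the lower bound in Theorem~\ref{thm:droplet}.

\section{Basic facts and definitions}\label{sec:tools}

Throughout, $p$ is sufficiently small, distances are measured in the $\ell^1$ norm, and
\[q:=-\log(1-p),\qquad m_*:=\frac1{2q}\log\frac1q.\]
We write $f\lesssim f'$ for $f=O(f')$, and $f\asymp f'$ if $f\lesssim f'\lesssim f$. Implicit constants, and the positive constants $c$ and $C$, never depend on $p$ or on a rectangle. From Section~\ref{sec:key} onwards they may depend on $r$. Only derivatives of bounded order will be used.

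\subsection{Preliminaries}\label{sec:prelim}

We use the following standard facts (see~\cite{AL,Hol}). The closure of a finite set is a union of internally filled rectangles at pairwise distance at least three. Two rectangles $T,T'$ within distance two span the smallest rectangle $S$ containing both; each dimension of $S$ exceeds the sum of those of $T$ and $T'$ by at most one, and $\phi(S)\le\phi(T)+\phi(T')$. An internally filled rectangle meets $A$ in its top row, in its bottom row, and in each pair of consecutive rows, and likewise for columns. Finally, the perimeter of the infected set never increases. Hence an internally filled rectangle $R$ contains at least $\phi(R)/2$ sites of $A$, and $\phi([T\cup B])\le\phi(T)+2|B|$ whenever $T$ and $[T\cup B]$ are rectangles.

\begin{lem}[Proposition~30 of~\cite{Hol}]\label{lem:split}
If $R$ is internally filled and $|R|\ge2$, then $R=[T\cup T']$ for some rectangles $T,T'\subsetneq R$ that are internally filled by disjoint subsets of $A$.
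\end{lem}

In particular, if $2\le\ell\le\phi(R)$, then $R$ contains an internally filled rectangle $T$ with $\ell\le\phi(T)\le2\ell$; this is the Aizenman--Lebowitz lemma. We also use Harris' inequality~\cite{Harris}, which says that increasing events are positively correlated, and the van den Berg--Kesten inequality~\cite{BK}, by which $T$ and $T'$ are internally filled by disjoint subsets of $A$ with probability at most $I(T)I(T')$.

\subsection{Analytic estimates}

Following Holroyd, let $e^{-g(z)}$ be the positive root of $\beta^2=(1-e^{-z})(\beta+e^{-z})$. He proved in~\cite{Hol} that $\int_0^\infty g=\lambda_1$. Define $t=t(z)\in(0,1)$ by the first of the following equations; the other two then follow:
\begin{equation}\label{eq:t}
e^{-z}=\frac{1-t}{1-t+t^2},\qquad e^{-g(z)}=\frac t{1-t+t^2},\qquad\frac{\mathrm dz}{\mathrm dt}=\frac{t(2-t)}{(1-t)(1-t+t^2)}.
\end{equation}
Thus $t^2\asymp\min\{z,1\}$ and $1-t\asymp e^{-z}$. Also $g(z)=\frac12\log(1/z)+O(1)$ for $z\le1$, and $g(z)\asymp e^{-2z}$ for $z\ge1$. Differentiating gives
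\begin{equation}\label{eq:g}
-g'(z)=\frac{(1-t)^2(1+t)}{t^2(2-t)},\qquad g''(z)=\frac{(1-t)^2(4-t+t^2)}{t^3(2-t)^3}\,e^{g(z)},
\end{equation}
so $g$, $-g'$ and $g''$ are positive and decreasing.

For real $a,b\ge1$ we always write
\[x=aq,\qquad y=bq,\qquad m=\frac{a+b}2,\qquad w=\frac{a-b}2,\qquad z=mq,\qquad t=t(z).\]
A function of $(a,b)$ is evaluated at a rectangle by substituting its width and height. Define the following functions of $m$:
\begin{gather*}
L:=\frac{t^2}q,\qquad N:=\frac{t(1-t)}{\sqrt q},\qquad k:=q\,\frac{(1-t)^2(3-t)}{t^2(2-t)^2},\\
\alpha:=\sqrt{(2+\sqrt2)k},\qquad U:=q^2g''(z),\qquad\omega:=\sqrt{8\alpha U}.
\end{gather*}
Informally, $L$ is the current length scale, $1/\alpha$ is the length of a run, and $N$ is the number of runs per scale. Note that $N$ is unimodal, and that $N\asymp1$ at $m=1$ and at $m=m_*$. We have
\begin{equation}\label{eq:sizes}
L\asymp\min\{m,1/q\},\quad N^2\asymp e^{-2z}L,\quad\alpha\asymp\frac NL\lesssim\frac1N,\quad U\asymp\frac{N^2}{L^3},\quad\omega\asymp\frac{N^{3/2}}{L^2}.
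\end{equation}
Each of these functions is a monomial in $q$, $t$ and $1-t$ times a smooth function of $t\in[0,1]$. By~\eqref{eq:t}, differentiation in $m$ preserves this form and divides the monomial by $L$. So \emph{each derivative gains a factor $1/L$}, which we will use without comment. For the same reason, $q^jg^{(j)}(z)=O(e^{-2z}L^{-j})$ for $j\ge1$. Primes on functions of $m$ denote $\mathrm d/\mathrm dm$.

The two corrections to $\alpha$ that we need are
\begin{equation}\label{eq:alphas}
\alpha_1:=-\frac\omega{8\alpha},\qquad\alpha_2:=\frac12\bigg(\frac{19\sqrt2-6}{64}\cdot\frac Uk+\Big(\frac32+\sqrt2\Big)\frac{\alpha'}\alpha-\frac{\omega'}{4\omega}-\Lambda\bigg).
\end{equation}
The function $\Lambda$ is given explicitly in~\eqref{eq:Lambda}. For now we need only that $L\Lambda$ is a smooth function of $t\in[0,1]$, equal to $2$ at $t=0$ and to $0$ at $t=1$. Set
\[\Theta(m):=2\int_1^m(\alpha+\alpha_1+\alpha_2).\]

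\begin{lem}\label{lem:Theta}
We have $\rho\asymp\exp(\Theta(m_*)-2\lambda_1/q)$. Moreover, if $1\le m\le m'\le m_*$, then $\Theta(m)\le\Theta(m')+O(1)$ and $|\Theta(m)|\lesssim\min\{m,1/q\}^{1/2}$.
\end{lem}

\begin{proof}
By~\eqref{eq:t} and~\eqref{eq:g}, $\int_0^\infty\alpha\md m=\lambda_2q^{-1/2}$ and $\int_0^\infty\alpha_1\md m=-\lambda_3q^{-1/4}$. Also
\begin{equation}\label{eq:dm}
\frac{\mathrm dm}L=\frac{(2-t)\md t}{t(1-t)(1-t+t^2)},
\end{equation}
with $t\asymp\sqrt q$ at $m=1$ and $1-t\asymp\sqrt q$ at $m=m_*$. Since $|\alpha_1|\asymp N^{1/2}/L$, restricting the two integrals to $[1,m_*]$ changes them by $O(1)$. Next, $L\cdot(U/k,\,\alpha'/\alpha,\,\omega'/\omega,\,\Lambda)$ is a smooth function of $t\in[0,1]$, equal to $(\frac23,-\frac12,-\frac54,2)$ at $t=0$ and to $(2,-1,-\frac32,0)$ at $t=1$. By~\eqref{eq:dm}, its integral against $\mathrm dm/L$ over $[1,m_*]$ is $(\frac53,-1,-2,2)\log(1/q)+O(1)$. Hence
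\[2\int_1^{m_*}\alpha_2=\bigg(\frac53\cdot\frac{19\sqrt2-6}{64}-3-\sqrt2\bigg)\log\frac1q+O(1)=-2\lambda_4\log\frac1q+O(1).\]
As $1/q=1/p+O(1)$, the first claim follows. For the others, note that on $[1,m_*]$ the integrand of $\Theta$ is $O(N/L)$, and is positive unless $N=O(1)$, and use~\eqref{eq:dm}.
\end{proof}

\subsection{The weight of a rectangle}

Define
\[W(a,b):=\frac1q\int_0^xg+\frac1q\int_0^yg+\frac{a-b}2\big(g(y)-g(x)\big).\]
Its partial derivatives are $W_a=g(y)-V_1$ and $W_b=g(x)-V_2$, where
\begin{equation}\label{eq:V}
V_1:=\frac12\int_y^x(\zeta-y)g''(\zeta)\md\zeta\ge0,\qquad V_2:=\frac12\int_y^x(x-\zeta)g''(\zeta)\md\zeta\ge0,
\end{equation}
and
\begin{equation}\label{eq:W2}
W_{aa}=-q^2wg''(x),\qquad W_{bb}=q^2wg''(y),\qquad W_{ab}=\frac q2\big(g'(x)+g'(y)\big).
\end{equation}
If $a\ge b$ then $V_2\ge V_1$, since $g''$ is decreasing, and so $W_a\ge W_b$. Therefore $W(a,b)\ge W(m,m)=\frac2q\int_0^zg$. The \emph{weight} of a rectangle, and its truncation, are
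\[\Psi:=\exp\big(W-\Theta(m)\big),\qquad\Psi_*:=\exp\big(W-\Theta(\min\{m,m_*\})\big).\]
For a square $R$, one should think of $\Psi(R)$ as roughly $1/I(R)$. By Lemma~\ref{lem:Theta},
\begin{equation}\label{eq:top}
\rho\,\Psi_*\gtrsim1\qquad\text{if }m\ge m_*-2/q.
\end{equation}

We can also write $W=a\,u(x,y)+b\,u(y,x)$, where
\[u(x,y):=h(x)+\frac{g(y)}2,\qquad h(x):=\frac1x\int_0^xg-\frac{g(x)}2.\]
Here $h(x)\gtrsim\min\{1,1/x\}$ and
\begin{equation}\label{eq:h}
-h'(x)=\frac1{2x^2}\int_0^x\zeta^2g''(\zeta)\md\zeta\asymp\frac{\min\{x,1\}}{x^2},
\end{equation}
so $u$ is positive and decreasing in both variables. Moreover $h(x)-g(x)/2=\frac1x\int_0^x\zeta|g'(\zeta)|\md\zeta$ is bounded, so $u(x,y)-u(y,x)=O(1)$. It also follows that, for a fixed rectangle $S$ with shorter side $b$ and all sufficiently small $p$,
\begin{equation}\label{eq:bottom}
\big(C\phi(S)p\big)^{-\phi(S)/2}\le\Psi(S)\le(bp/C)^{-\phi(S)/2}.
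\end{equation}

The next lemma says that merging two droplets is wasteful.

\begin{lem}\label{lem:merge}
There is an absolute constant $c>0$ with the following property. If $T$, $T'$ and $S=[T\cup T']$ are rectangles, and $\phi(T')\le\phi(T)\le2m_*$, then
\[\frac{\Psi_*(S)}{\Psi(T)\Psi(T')}\lesssim\exp\bigg(-c\min\Big\{\phi(T')\log\frac{2\phi(S)}{\phi(T')},\,q^{-2/3}\Big\}\bigg).\]
\end{lem}

\begin{proof}
Put $i=\phi(T')$ and $j=\phi(S)$, and let $\Delta$ denote the minimum. By Lemma~\ref{lem:Theta}, the factors involving $\Theta$ contribute at most $\exp(O(\min\{i,1/q\}^{1/2}))\le\exp(O(\Delta^{3/4}))$. So it suffices to show that $W(T)+W(T')-W(S)\ge c\Delta-O(1)$.

Let $(a,b)$ and $(a',b')$ be the dimensions of $S$ and $T'$, and let $x'=a'q$. We may assume by symmetry that $a/a'\ge j/i$. By the properties of $u$, and the bounds on the dimensions of $S$ in Section~\ref{sec:prelim},
\[W(T)+W(T')-W(S)\ge a'\big(h(x')-h(x)\big)+\frac{b'}2\big(g(x')-g(x)\big)+\big(\phi(T)+i-j\big)h(jq)-O(1),\]
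and the first three terms on the right are non-negative. If $j<3i/2$, the third is $\gtrsim\min\{j,1/q\}\gtrsim\Delta$. So let $j\ge3i/2$. If $x'>1$, the first is $\gtrsim a'/x'=1/q$, by~\eqref{eq:h}. If $x'\le1$, the sum of the first two is $\gtrsim i\log\min\{j/i,\,2/x'\}$. This is $\gtrsim\Delta$, because either $i\ge q^{-2/3}$, or $x'\le q^{1/3}$ and hence $\log(2/x')\gtrsim\log(2j)$.
\end{proof}

\section{The key lemmas}\label{sec:key}

\subsection{An exact recursion}

Fix an integer $r\ge1$.

\begin{defn}
A \emph{helper} of a rectangle $T$ is a non-empty set $B\subset\Z^2\setminus T$ with $|B|\le r$ such that $[T\cup B]$ is a rectangle. A \emph{move} replaces $T$ by $[T\cup B]$, where $B\subset A$ is a helper of $T$. We say that $S$ \emph{can grow to} $T$ if some (possibly empty) sequence of moves leads from $S$ to $T$, and we write $P(S,T)$ for the probability of this event. If in addition $A$ contains no helper of $T$, we say that $S$ \emph{stops at} $T$.
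\end{defn}

The event that $S$ can grow to $T$ depends only on $A\cap(T\setminus S)$. If $T\subset T'$ and $B$ is a helper of $T$, then $B\setminus T'$ is either empty or a helper of $T'$. Hence moves cannot lead out of a rectangle that has no infected helper. In particular, if $S$ stops at $T$, then every maximal sequence of moves from $S$ ends at $T$.

Let $K(T,R)$ be the probability that $A\cap R$ contains no helper of $T$. For $d\in\{0,1,2,\dots\}^4$, let $T+d$ be the rectangle obtained by moving the right, top, left and bottom sides of $T$ outwards by $d_1$, $d_2$, $d_3$ and $d_4$. Define numbers $c_T(d)$, and an operator $\cL$ on functions of a rectangle, by
\[K(T,T+d)=\sum_{d'\le d}c_T(d'),\qquad\cL f(T):=\sum_dc_T(d)f(T+d).\]
The \emph{buffer} of a side of $T$ consists of the two lines of the same length just outside it. Let $\cM(T)$ be the family of inclusion-minimal helpers of $T$ that avoid all four buffers. Its members of size one are the four \emph{corner sites}, which are diagonally adjacent to the corners of $T$.

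\begin{lem}\label{lem:form}
Each member of $\cM(T)$ lies within distance $O(r)$ of a single corner of $T$. If $\cB\subset\cM(T)$ has union $B$, then $[T\cup B]=T+d(B)$ with $\sum_id_i(B)\le2|B|$. If $T$ has dimensions $(a,b)$, and $z_1=z_3=y$ and $z_2=z_4=x$, then
\begin{equation}\label{eq:gen}
\sum_dc_T(d)\prod_{i=1}^4E_i^{d_i}=\sum_{\cB\subset\cM(T)}(-1)^{|\cB|}p^{|B|}\prod_{i=1}^4\bigg((1-E_i)\sum_{j\ge d_i(B)}e^{-z_i\min\{j,2\}}E_i^j\bigg).
\end{equation}
This is a polynomial of bounded degree in the indeterminates $E_1,\dots,E_4$.
\end{lem}

\begin{proof}
Let $B\in\cM(T)$. Some rectangle of $[B]$ is within distance two of $T$, so by minimality $[B]$ is a single rectangle, with $\phi([B])\le2r$. Suppose that its columns were all columns of $T$. Then $B$ would avoid the rows within distance two of $T$. But $[B]$ meets these rows, so they include its top row, its bottom row or two consecutive rows of it, which is impossible. So $[B]$ sticks out of $T$ horizontally, and similarly vertically. This proves the first claim.

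The second claim follows from Section~\ref{sec:prelim}. For~\eqref{eq:gen}, note that $A\cap(T+d)$ contains no helper if and only if it avoids the buffers and contains no member of $\cM(T)$. These events are independent. The first has probability $\prod_ie^{-z_i\min\{d_i,2\}}$, and by inclusion--exclusion the second has probability $\sum_{\cB:\,d(B)\le d}(-1)^{|\cB|}p^{|B|}$.
\end{proof}

\begin{lem}\label{lem:green}
For every rectangle $S$ and every function $f$ with $\sum_{R\supset S}|f(R)|<\infty$,
\begin{equation}\label{eq:green}
f(S)=\sum_TP(S,T)\,\cL f(T).
\end{equation}
Moreover, $S$ stops at $T$ with probability $P(S,T)\,\cL1(T)$.
\end{lem}

\begin{proof}
Let $R\supset S$. There is exactly one $T\subset R$ such that $S$ can grow to $T$ and $A\cap R$ contains no helper of $T$. These two events depend on disjoint sets of sites, so
\[1=\sum_{T\subset R}P(S,T)K(T,R)=\sum_{T,d\,:\,T+d\subset R}P(S,T)c_T(d).\]
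By induction on $R$, the sum of $P(S,T)c_T(d)$ over $T+d=R$ is $1$ if $R=S$, and $0$ otherwise. Multiplying by $f(R)$ and summing gives~\eqref{eq:green}. The last claim holds since $\cL1(T)=K(T,\Z^2)$.
\end{proof}

\subsection{The test functions}

Fix a smooth function $\chi\colon\mathbb R\to[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Set
\[\xi:=\sqrt\omega\,w,\qquad\omega_1:=\frac{\alpha\omega'}\omega-\frac U{8\alpha},\qquad G:=\frac{\omega+\omega_1}2\,w^2+\frac{U^2}{2\omega}\,w^4,\]
so that $G=\xi^2/2+O(N^{-1/2}(\xi^2+\xi^4))$. Let
\[\Gamma:=e^{-G}\,\chi\big(|\xi|/\log N\big)\big(1-\chi(N/2)\big),\]
which is smooth, bounded, and zero if $N\le2$. Given a large constant $M=M(r)$, put
\[\vartheta:=\frac M{N^{1/8}L},\qquad D:=\exp\bigg(-2\int_1^m\vartheta\bigg).\]
By~\eqref{eq:dm}, $e^{-O(M)}\le D\le1$ for $m\le m_*$, while $D$ decays doubly exponentially as $m\to\infty$. Our two test functions are
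\[\psi:=\Psi\,\Gamma\qquad\text{and}\qquad\psi_+:=\Psi D\big(\Gamma+N^{-5/8}\big).\]
The decay of $D$ ensures that~\eqref{eq:green} applies to $\psi_+$. The following three lemmas are proved in the Appendix.

\begin{lem}\label{lem:key:approx}
If $N$ is sufficiently large, then $|\cL\psi|\le\alpha^4N^{-6/5}\Psi$.
\end{lem}

\begin{lem}\label{lem:key:super}
If $M$ is sufficiently large, then $\cL\psi_+\ge0$ for every rectangle. Moreover,
\begin{itemize}
\item[$(a)$] $\cL\psi_+\gtrsim\alpha^4N^{-9/8}\Psi$ if $m\le m_*$;
\item[$(b)$] $\cL\psi_+\gtrsim e^{-8\min\{x,y\}}\Psi$ if $m_*-2/q\le m\le m_*$.
\end{itemize}
\end{lem}

\begin{lem}\label{lem:key:crude}
Let $m\le m_*$, and suppose that for each $j\ge0$ the derivatives of $f$ of order $j$ are $O(q^j)$ within bounded distance of $(a,b)$. Then $|\cL f(a,b)|\lesssim e^{-8\min\{x,y\}}$.
\end{lem}

\section{Growth and merging}\label{sec:growth}

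\subsection{A single droplet}

Let $\Pi(S)$ be the probability that $S$ can grow to some rectangle $T$ with $\phi(T)\ge2m_*$.

\begin{prop}\label{prop:upper}
For every rectangle $S$,
\[\sum_{T\,:\,\phi(T)\le2m_*}P(S,T)\,\frac{\Psi(T)}{\phi(T)^4}\lesssim\Psi_*(S)\qquad\text{and}\qquad\Pi(S)\lesssim\rho\,\Psi_*(S).\]
\end{prop}

\begin{proof}
By~\eqref{eq:top} we may assume that $\phi(S)\le2m_*$. By Lemma~\ref{lem:green},
\begin{equation}\label{eq:mass}
\sum_TP(S,T)\,\cL\psi_+(T)=\psi_+(S)\lesssim\Psi(S),
\end{equation}
and every term is non-negative. The first bound now follows from Lemma~\ref{lem:key:super}$(a)$, since $\alpha^4N^{-9/8}\gtrsim L^{-4}\gtrsim m^{-4}$ for $m\le m_*$.

For the second, let $f=\chi(q(m-m_*)+2)$, which vanishes for $m\ge m_*$. By~\eqref{eq:top} we may assume that $f(S)=1$. Subtracting from~\eqref{eq:green} the probability that $S$ stops at a rectangle with $m<m_*$, we get
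\[\Pi(S)=\sum_{T\,:\,\phi(T)<2m_*}P(S,T)\,\cL(f-1)(T).\]
Only rectangles with $m\ge m_*-2/q$ contribute. For these, $|\cL(f-1)|\lesssim\rho\,\cL\psi_+$, by Lemmas~\ref{lem:key:super}$(b)$ and~\ref{lem:key:crude} and by~\eqref{eq:top}. Now apply~\eqref{eq:mass}.
\end{proof}

\begin{prop}\label{prop:lower}
Let $r=1$. With probability at least $c\rho$, a given site is infected and can grow to arbitrarily large rectangles.
\end{prop}

\begin{proof}
Let $N_0$ be a large constant, and let $m_1$ be the larger solution of $N=N_0$. Then $m_1=m_*-O(1/q)$ and $m_1+2/q\le m_*$. Let $S$ be a smallest square with $N\ge N_0$, which has bounded size, and apply~\eqref{eq:green} to $f=\psi\cdot\chi(q(m-m_1))$. Note that $f(S)=\Psi(S)$.

If $T\supset S$ has $m\le m_1$, then $N\ge N_0$, and so $|\cL f|=|\cL\psi|\le CN_0^{-3/40}\cL\psi_+$, where $C$ does not depend on $N_0$. By~\eqref{eq:mass}, these terms contribute at most $\Psi(S)/2$ if $N_0$ is large enough. The other non-zero terms have $m_1\le m\le m_1+2/q$ and $|w|\le1/q$. There Lemma~\ref{lem:key:crude} applies to $\rho f$, by Lemma~\ref{lem:Theta}, so
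\[\rho\,|\cL f|\lesssim q^4\lesssim e^{-4q(a+b+1)}=\cL1.\]
Therefore, with probability $\gtrsim\rho\Psi(S)$, the square $S$ stops at a rectangle whose sides are both at least $m_0:=m_1-1/q$. Independently, the diagonal of $S$ is infected with probability $p^{\phi(S)/2}$. By~\eqref{eq:bottom}, a given site is thus infected and stops at such a rectangle with probability $\gtrsim\rho$.

It remains to show that a droplet of this size grows forever with probability bounded away from zero. Starting from the infected site, examine the sites within distance two of the current rectangle one at a time, and make a move as soon as an infected one is found. Halt when both sides are first at least $m_0$. By symmetry, suppose that the last move extended the right side, and translate so that the top right corner is $(0,0)$. Then every examined site $(i,j)$ has $i\le1$ and $j\le2$. Consider the event that $A$ meets each of the sets
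\[\{2\}\times(-m_0,0],\qquad[2,1/q]\times\{2\},\]
and, for all $i,j\ge2$, each of the sets
\[\{i+1,i+2\}\times\big(-m_0,\max\{0,i-1/q\}\big],\qquad(-m_0,j]\times\{j+1,j+2\}.\]
None of these sites has been examined. The last two sets are missed with probability $O(qe^{-2qi})$ and $O(qe^{-2qj})$, so by Harris' inequality the event has probability at least $c$.

Suppose that it occurs, and that growth stops with top right corner $(i,j)$. The first set forces $i\ge2$, and the third then forces $0\le j<i-1/q$. Now the second forces $j\ge2$, and the fourth forces $i<j$. This is a contradiction.
\end{proof}

\subsection{Merging droplets}

From now on $r$ is a sufficiently large constant. Call $(T,T')$ a \emph{large pair} if each of $T$ and $T'$ has more than $r$ sites and semi-perimeter at most $2m_*$, and $[T\cup T']$ is a rectangle strictly containing both. Call $S$ a \emph{source} if it is a single infected site, or if $S=[T\cup T']$ for a large pair that is internally filled by disjoint subsets of $A$. This event depends only on $A\cap S$. Its probability is at most $Z(S)$, where $Z(S):=p$ if $|S|=1$, and otherwise
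\[Z(S):=\sum_{\text{large pairs with }[T\cup T']=S}I(T)I(T').\]

\begin{lem}\label{lem:source}
Let $R$ be internally filled, and suppose that each internally filled rectangle $T\subsetneq R$ has $\phi(T)\le2m_*$. Then some source $S\subset R$ can grow to $R$.
\end{lem}

\begin{proof}
If $R$ is not itself a source, then Lemma~\ref{lem:split} gives $R=[T\cup T']$ with $|T'|\le r$, say. Then $(A\cap T')\setminus T$ is a helper of $T$, so $T$ can grow to $R$. Apply induction to $T$.
\end{proof}

We write $\sum^*$ for a sum over rectangles with bottom left corner at the origin.

\begin{lem}\label{lem:sources}
We have $\sum^*_S\phi(S)^4Z(S)\Psi_*(S)=O(1)$. Moreover, $I(R)\Psi(R)\lesssim\phi(R)^4$ whenever $\phi(R)\le2m_*$.
\end{lem}

\begin{proof}
Let $\Sigma(j):=\sum^*_{\phi(S)\le j}Z(S)\Psi_*(S)$. If $\phi(R)\le2m_*$, then $I(R)\le\sum_{S\subset R}Z(S)P(S,R)$ by Lemma~\ref{lem:source}. So translation invariance and Proposition~\ref{prop:upper} give
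\begin{equation}\label{eq:IPsi}
I(R)\Psi(R)\lesssim\phi(R)^4\,\Sigma(\phi(R)).
\end{equation}
Up to translation, at most $j^9$ large pairs have $\phi([T\cup T'])=j$. Hence, by Lemma~\ref{lem:merge}, for $j\ge3$ we have
\begin{equation}\label{eq:rec}
\Sigma(j)-\Sigma(j-1)\lesssim j^{17}\max_{i,i'}\,\Sigma(i)\,\Sigma(i')\Big((i/2j)^{ci}+e^{-cq^{-2/3}}\Big),
\end{equation}
where $i\le i'<j$ are the semi-perimeters of such a pair. Here $i\ge2\sqrt r$ and $j\le4m_*$. Since $i\log(2j/i)$ is concave in $i$, the constant $c$ is absolute, and $r$ is large, we have $(i/2j)^{ci/2}\lesssim j^{-19}$. Thus
\begin{equation}\label{eq:rec2}
\Sigma(j)-\Sigma(j-1)\lesssim j^{-10}\,\Sigma(j-1)^2.
\end{equation}

To start an induction, we claim that $\Sigma_0(j):=\limsup_{p\to0}\Sigma(j)$ is bounded. Fix a large pair, and let $S=[T\cup T']$ have shorter side $b$ and semi-perimeter $j$. An internally filled $T$ contains at least $\phi(T)/2$ infected sites, so $I(T)\le(Cbp)^{\phi(T)/2}$ for small $p$, and likewise for $T'$. By~\eqref{eq:bottom},
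\[I(T)I(T')\Psi(S)\le C^j(bp)^{(\phi(T)+\phi(T')-j)/2}.\]
So $\Sigma_0(j)\le C^j$, and only pairs with $i+i'=j$ contribute to~\eqref{eq:rec} in the limit. If $i\le\delta j$, for a small constant $\delta>0$, then $\Sigma_0(i)(i/2j)^{ci}\le(i/2j)^{ci/2}\lesssim j^{-19}$. Otherwise $(i/2j)^{ci}$ is exponentially small in $j$. Hence, for some $\delta'>0$,
\[\Sigma_0(j)\le\big(1+O(j^{-2})\big)\Sigma_0(j-1)+O\big(e^{-2\delta'j}\big)\max_{0<i<j}\Sigma_0(i)\Sigma_0(j-i).\]
This improves any bound $\Sigma_0(j)=O(e^{\beta j})$ to $\Sigma_0(j)=O(e^{\max\{\beta-\delta',0\}j})$. After finitely many such steps we obtain $\sup_j\Sigma_0(j)=:C_0<\infty$, as claimed.

Now let $j_0$ be a large constant. For small $p$ we have $\Sigma(j_0)\le C_0+1$, and then~\eqref{eq:rec2} gives $\Sigma(j)\le C_0+2$ for all $j$, by induction. The lemma follows from~\eqref{eq:IPsi} and~\eqref{eq:rec2}.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:window}}\label{sec:proof}

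We begin with the density of large droplets.

\begin{proof}[Proof of Theorem~\ref{thm:droplet}]
Note that $\ell\ge2m_*$. If $\cE_\ell(Q)$ occurs, apply Lemma~\ref{lem:source} to a minimal internally filled $R\subset Q$ with $\phi(R)\ge2m_*$. By Proposition~\ref{prop:upper} and Lemma~\ref{lem:sources},
\[\Pr_p\big(\cE_\ell(Q)\big)\le|Q|\ssum_SZ(S)\Pi(S)\lesssim|Q|\rho.\]

For the lower bound, call a site $v\in Q$ \emph{successful} if it is at distance at least $2\ell$ from the complement of $Q$, is infected, and can grow to semi-perimeter at least $\ell$ using only helpers of size one. Let $Y$ be the number of successful sites. Each of these moves increases $\phi$ by at most two, so $Y>0$ implies $\cE_\ell(Q)$. By Proposition~\ref{prop:lower}, $\Ex[Y]\gtrsim|Q|\rho$. By the Cauchy--Schwarz inequality, it therefore suffices to prove that $\Ex[Y^2]\lesssim\Ex[Y]+|Q|\rho$.

Pairs of sites within distance $10r$ contribute $O(\Ex[Y])$. Let $v,v'$ be successful sites that are further apart. Each gives an increasing sequence of internally filled rectangles, and we end each sequence at its last member with $\phi\le2m_*$.

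Suppose first that the two last members are disjoint. By Lemma~\ref{lem:sources} and~\eqref{eq:top}, a given rectangle of their size is internally filled with probability at most $p^{-O(1)}\rho$. So the expected number of such pairs $v,v'$ is at most $p^{-O(1)}\rho^2\le\rho$.

Otherwise, start from the first members with more than $r$ sites, which are disjoint, and advance in one sequence at a time. Let $(T,T')$ be the pair just before they first intersect. Every site added in a move is within distance two of the previous rectangle, so $(T,T')$ is a large pair. The rectangle $S=[T\cup T']$ contains $v$, and so cannot stop before it reaches semi-perimeter $\ell$. There are at most $\phi(S)^4$ choices for $v,v'\in S$. So the expected number of such pairs is at most
\[|Q|\ssum_S\phi(S)^4Z(S)\Pi(S)\lesssim|Q|\rho,\]
again by Proposition~\ref{prop:upper} and Lemma~\ref{lem:sources}.
\end{proof}

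\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:window}]
Let $p_0$ be the small solution of $n^2\rho(p_0)=1$, that is,
\[p_0\log n=\lambda_1-\lambda_2p_0^{1/2}+\lambda_3p_0^{3/4}+\lambda_4p_0\log(1/p_0).\]
Substituting $p_0=(\lambda_1/\log n)(1+O((\log n)^{-1/2}))$ on the right, we see that $p_0$ has the expansion in Theorem~\ref{thm:main}. Let $p=p_0+s/(\log n)^2$ with $s$ bounded, so that $n^2\rho(p)=e^{2s/\lambda_1}+o(1)$. Since $I_p([n]^2)$ is increasing in $p$, both theorems will follow if we find $c_n\asymp1$ such that, uniformly for bounded $s$,
\begin{equation}\label{eq:goal}
I_p\big([n]^2\big)=1-\exp\big(-c_ne^{2s/\lambda_1}\big)+o(1).
\end{equation}

Let $\ell=2\lceil(\log n)^{11/10}\rceil$, let $Q$ be a square of side $\ell'=\lceil(\log n)^{6/5}\rceil$, and set
\[v:=\log\frac{\Pr_p(\cE_\ell(Q))}{|Q|\rho(p)},\]
viewed as a function of $\theta=\log(p/(1-p))$. By Theorem~\ref{thm:droplet}, $v$ is bounded for $1/4\le p\log n\le1$. The function $(1+e^\theta)^{|Q|}\Pr_p(\cE_\ell(Q))$ is a sum of exponentials in $\theta$, and so is log-convex. Hence $v''\ge-|Q|p-O(1/p)\ge-C(\log n)^{7/5}$. Comparing $v(\theta)$ with $v(\theta\pm(\log n)^{-7/10})$ now gives $|v'|\lesssim(\log n)^{7/10}$ for $1/3\le p\log n\le2/3$. When $s$ is bounded, $\theta$ varies by only $O(1/\log n)$. So $e^v=c_n+o(1)$, where $c_n\asymp1$ is its value at $p_0$.

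Pack $\lfloor n/\ell'\rfloor^2$ disjoint copies of $Q$ into $[n]^2$, and let $\cE$ be the event that $\cE_\ell$ occurs in at least one of them. By independence, $\Pr_p(\cE)$ is given by the right-hand side of~\eqref{eq:goal}. It remains to compare $\cE$ with the event that $[n]^2$ is internally filled.

Suppose that $[n]^2$ is internally filled and $\cE$ fails. By the Aizenman--Lebowitz lemma, $\cE_\ell$ then occurs in the set of sites that are in no copy of $Q$, or within distance $2\ell$ of the boundary of one. This set has size $o(n^2)$, so by Theorem~\ref{thm:droplet} this has probability $o(1)$.

Conversely, for each copy $Q$, fix a nested sequence of squares from $Q$ to $[n]^2$, each obtained from the last by adding a row and a column. Consider the event that $A$ meets every horizontal or vertical segment of length $\ell/2$ in $Q$, and every added row and column (excluding their common corner). Together with $\cE_\ell(Q)$, it implies that $[n]^2$ is internally filled. It is increasing, and it fails with probability at most $2|Q|e^{-q\ell/2}+2\sum_{j\ge\ell'}e^{-qj}=o(1)$. By Harris' inequality and a union bound over the copies, the probability that $\cE$ occurs and $[n]^2$ is not internally filled is $o(n^2\rho)=o(1)$. This proves~\eqref{eq:goal}.
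\end{proof}

\section{Open problems}\label{sec:open}

We have not shown that the bounded sequence $c_n$ in~\eqref{eq:goal} converges.

\begin{conj}
The term $O(1)$ in Theorem~\ref{thm:main} tends to a limit as $n\to\infty$.
\end{conj}

The limit should be determined by the two regimes $m=O(1)$ and $m=m_*+O(1/q)$, where there is no small parameter, so it may have no closed form. There is some numerical support in the Frob\"ose model. For that model the calculation in the Appendix, carried out formally, gives $\lambda_3\approx1.929$ and $\lambda_4\approx1.381$. Subtracting the resulting four terms from the values computed in~\cite[Figure~1]{HT} leaves $0.69$, $0.65$, $0.62$ and $0.61$ at $p=2^{-12}$, $2^{-14}$, $2^{-16}$ and $2^{-17}$, respectively. The logarithmic term may explain why the fit in~\cite{HT2} suggested a third exponent close to $1/5$, rather than $1/4$.

It would also be interesting to apply the method to the modified model, whose second term is larger by at least a logarithmic factor~\cite{H23}, and in higher dimensions. There the first term is known~\cite{BBDM}, and the order of the second was conjectured by Uzzell~\cite{Uz}. The proof of Lemma~\ref{lem:green} does not use planarity, so the two-neighbour process on $[n]^d$ is a natural first case.

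\appendix
\section{Proof of Lemmas~\ref{lem:key:approx}--\ref{lem:key:crude}}

\subsection{The operator}

Fix integers $a,b\ge1$. By symmetry we may assume that $a\ge b$. Put $\gamma:=e^{-2y}$ and $L_b:=t(y)^2/q$, and given a function $f$, let
\[\tilde f(i,j):=f(a+i,b+j)\,e^{-ig(y)-jg(x)}.\]
By Lemma~\ref{lem:form}, $\cL f(a,b)$ depends only on the values of $\tilde f$ in a square $[0,O(1)]^2$, which we call \emph{the box}. Let $\tau_1,\tau_2$ be the unit shifts in $i$ and $j$. Substituting~\eqref{eq:t} into~\eqref{eq:gen}, and writing $d=d(B)$, we get
\begin{equation}\label{eq:L}
\cL f(a,b)=\sum_{\cB}(-1)^{|\cB|}p^{|B|}X^y_{d_1}(\tau_1)X^y_{d_3}(\tau_1)X^x_{d_2}(\tau_2)X^x_{d_4}(\tau_2)\tilde f(0,0),
\end{equation}
where, with $t=t(\zeta)$ and for $l\ge2$,
\[X_0^\zeta(\tau)=1-t\tau-(1-t)\tau^2,\quad X_1^\zeta(\tau)=\frac{1-t}t\,\tau(1-t\tau),\quad X_l^\zeta(\tau)=\frac{(1-t)^2}{t^2}e^{(l-2)g(\zeta)}\tau^l.\]
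Since $\sum_id_i\le2|B|$ and $t^2\gtrsim q$, the operator in~\eqref{eq:L} is a polynomial in $\tau_1,\tau_2$ with bounded coefficients and constant term $1$.

Write $\nabla=1-\tau$. As a polynomial in $\nabla$, each $t^lX_l^\zeta$ has bounded coefficients. Its constant term is $O(e^{-2\zeta})$, and is zero if $l=0$. Suppose that $0<\sigma_1\le\sigma_2\le1$, and that $\nabla_1^l\nabla_2^{l'}\tilde f(0,0)=O(\sigma_1^l\sigma_2^{l'})$ for all $l,l'$ that occur. Then the term of~\eqref{eq:L} indexed by $\cB$ is
\begin{equation}\label{eq:term}
O\Big(\sigma_1^2\sigma_2^2\,L_b^{-|B|}(1+\gamma/\sigma_1)^{n(B)}\Big),
\end{equation}
where $n(B)\le\min\{2|B|,4\}$ is the number of non-zero coordinates of $d(B)$.

\begin{proof}[Proof of Lemma~\ref{lem:key:crude}]
Apply~\eqref{eq:term} with $\sigma_1=\sigma_2=\gamma$. Its hypothesis is trivial if $y\le1$. Otherwise it holds because $g(x)\le g(y)\lesssim\gamma$ and $q\le\gamma$.
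\end{proof}

Near the diagonal, $\cL$ is close to a differential operator. With $t=t(z)$, set
\[\kappa:=\frac{4-3t}{2(2-t)},\qquad\beta_0:=\sqrt q\,\frac{(1-t)^2}{t(2-t)},\qquad\beta_1:=\sqrt q\,\frac{(1-t)(2t-1)}{t(2-t)}.\]
Let $k_1:=-qg'(z)$ and $k_2:=\beta_0^2$, and note that $k_1+k_2=k$, by~\eqref{eq:g}. Define
\begin{align*}
F_0(s_1,s_2)&:=s_1^2s_2^2-4k_2s_1s_2+2k_2^2,\\
F_1(s_1,s_2)&:=(s_1+s_2)\big(-2\kappa F_0-4\beta_0(\beta_1+\kappa\beta_0)(s_1s_2-k_2)+2\sqrt q\,\beta_0k_2\big),
\end{align*}
and write $F[f]:=F(-\partial_i,-\partial_j)\tilde f(0,0)$.

\begin{lem}\label{lem:cont}
Suppose that $N$ is large, that $w=O(LN^{-1/2})$, and that for each $l\ge0$ the derivatives of $\tilde f$ of order $l$ are $O(\alpha^l)$ on the box. Then
\[\cL f(a,b)=c_0\big(F_0[f]+F_1[f]\big)+O\big(\alpha^4(1/N+w/L)^2\big),\]
where $c_0=(2-t(x))^2(2-t(y))^2\asymp1$. Moreover, $F_0[f]=O(\alpha^4)$ and $F_1[f]=O(\alpha^4/N)$.
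\end{lem}

\begin{proof}
Here $L_b\asymp L\gtrsim N^2$ and $\gamma/\alpha\asymp N$. So by~\eqref{eq:term}, the term indexed by $\cB$ is $O(\alpha^4N^{n(B)-2|B|})$. This is $O(\alpha^4N^{-2})$ if $|B|\ge3$. The same holds if $\cB$ consists of one helper of size two, since then $n(B)\le2$ by Lemma~\ref{lem:form}. In the remaining terms, $B$ consists of at most two corner sites.

By Taylor's theorem we may write $\tau=e^{-s}$, where $s=-\partial$ counts as a quantity of size $\alpha$. We have $\beta_0,\beta_1=O(\alpha)$ and $\alpha,\sqrt q=O(1/N)$, and
\[\frac{X_0}{2-t}=s-\kappa s^2+O(\alpha N^{-2}),\qquad\frac{\sqrt p\,X_1}{2-t}=\beta_0+\beta_1s+O(\alpha N^{-2}).\]
Suppose first that $x=y$. After dividing by $c_0$, the terms with no corner site, one corner site, two opposite corner sites and two adjacent corner sites contribute, respectively,
\begin{gather*}
s_1^2s_2^2\big(1-2\kappa(s_1+s_2)\big),\qquad-4s_1s_2\big(\beta_0^2+\beta_0(\beta_1-\kappa\beta_0)(s_1+s_2)\big),\\
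2\beta_0^4+4\beta_0^3\beta_1(s_1+s_2),\qquad2\sqrt q\,\beta_0^3(s_1+s_2),
\end{gather*}
up to $O(\alpha^4N^{-2})$. Their sum is $F_0+F_1$. In general the coefficients are evaluated at $x$ or $y$ instead of $z$. In $F_1$ this causes an error $O(\alpha^4w/(NL))$. In $F_0$ it replaces $k_2$ by $\beta_0(x)\beta_0(y)=k_2(1+O(w^2/L^2))$.
\end{proof}

Observe that $F_0[f]=\partial_i^2\partial_j^2(e^{-k_2ij}\tilde f)(0,0)$. So if $f=e^\Phi$, and we put
\[s_1=g(y)-\Phi_a,\qquad s_2=g(x)-\Phi_b,\qquad\hat k=k_2-\Phi_{ab},\]
then
\begin{multline}\label{eq:F0}
F_0[f]/f=s_1^2s_2^2-4\hat ks_1s_2+2\hat k^2+\Phi_{aa}s_2^2+\Phi_{bb}s_1^2+\Phi_{aa}\Phi_{bb}\\-2\Phi_{aab}s_2-2\Phi_{abb}s_1+\Phi_{aabb}.
\end{multline}
Let $\cQ(\zeta):=\zeta^2-4k\zeta+2k^2$. Its larger root is $\alpha^2$, and $\cQ'(\alpha^2)=2\sqrt2\,k$.

\subsection{The approximate solution}

Put $\eps:=N^{-1/4}$, and let $\tO(\cdot)$ hide powers of $\log N$. By~\eqref{eq:sizes},
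\[1/L\asymp\alpha\eps^4,\qquad U\asymp\alpha^3\eps^4,\qquad\omega\asymp\alpha^2\eps^2,\qquad w\asymp\xi/(\alpha\eps),\qquad Uw^2\asymp\alpha\eps^2\xi^2.\]

\begin{proof}[Proof of Lemma~\ref{lem:key:approx}]
If $\xi>3\log N$, then $\tilde\psi$ vanishes on the box. If $\frac12\log N<\xi\le3\log N$, then its derivatives of order $l$ are $O(N^{-10}\alpha^l\Psi)$, and we are done by Lemma~\ref{lem:cont}. So let $\xi\le\frac12\log N$. Then $\psi=e^\Phi$ on the box, where $\Phi=W-\Theta-G$, and $w/L=\tO(\eps^3)$. By Lemma~\ref{lem:cont}, it suffices to show that $F_0[\psi]+F_1[\psi]=\tO(\alpha^4\eps^5\psi)$.

Below, $\approx$ means equality up to $\tO(\alpha^l\eps^5)$, where $l$ is the total order of differentiation in the expression concerned. For example, $l=1$ for $s_1$, and $l=4$ for $F_0[\psi]/\psi$. Put
\[\bar s:=\alpha+(\alpha_1+Uw^2)+\Big(\alpha_2+\frac{\omega'w^2}4\Big),\qquad\delta:=\frac{G_w}2,\qquad\varrho:=\frac{G_{ww}}4,\]
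so that $\delta=\omega w/2+\tO(\alpha\eps^3)$ and $\varrho=\omega/4+\tO(\alpha^2\eps^4)$. We have $2\partial_a=\partial_m+\partial_w$ and $2\partial_b=\partial_m-\partial_w$, and $V_1,V_2=Uw^2(1+O(w/L))$. So~\eqref{eq:W2} gives
\begin{gather*}
s_1\approx\bar s+\delta,\qquad s_2\approx\bar s-\delta,\qquad\hat k\approx k+\frac{\alpha'}2-\varrho,\qquad\Phi_{aab}\approx\Phi_{abb}\approx\frac U2,\\
\Phi_{aa}\approx-\frac{\alpha'}2-\varrho-Uw,\qquad\Phi_{bb}\approx-\frac{\alpha'}2-\varrho+Uw,\qquad\Phi_{aabb}\approx0.
\end{gather*}
Substituting into~\eqref{eq:F0},
\[F_0[\psi]/\psi\approx\cQ(\bar s^2-\delta^2+\varrho)+2\varrho^2-4\varrho\delta^2+4\alpha Uw\delta-2\alpha U+(2k-3\alpha^2)\alpha'.\]
Since $\omega^2=8\alpha U$, we have $2\varrho^2\approx\alpha U$ and $\varrho\delta^2\approx\alpha Uw\delta$. Next,
\begin{align*}
\bar s^2-\delta^2+\varrho-\alpha^2\approx{}&\Big(2\alpha\alpha_1+\frac\omega4\Big)+\Big(2\alpha U-\frac{\omega^2}4\Big)w^2+\Big(2\alpha\alpha_2+\alpha_1^2+\frac{\omega_1}4\Big)\\
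&+\Big(\frac{\alpha\omega'}2+2\alpha_1U-\frac{\omega\omega_1}2+\frac{3U^2}{2\omega}\Big)w^2,
\end{align*}
the two terms $\pm U^2w^4$ having cancelled. By the definitions of $\alpha_1$, $\omega$ and $\omega_1$, every bracket except the third vanishes. Therefore
\begin{equation}\label{eq:F0psi}
F_0[\psi]/\psi\approx2\sqrt2\,k\alpha\Big(2\alpha_2+\frac{3U}{32\alpha^2}+\frac{\omega'}{4\omega}\Big)-\alpha U-(4+3\sqrt2)k\alpha'.
\end{equation}

The term $F_1$ is smaller by a factor $\eps^4$. So to evaluate it we may replace $\tilde\psi/\psi(a,b)$ by $\exp(-\alpha i-\alpha j-k_1ij)$, whose derivatives of order $l$ at the origin agree with it up to $\tO(\alpha^l\eps)$. On this function, a polynomial $F$ takes the value $(e^{-k_1\partial_{s_1}\partial_{s_2}}F)(\alpha,\alpha)$. Note that $e^{-k_1\partial_{s_1}\partial_{s_2}}F_0=\cQ(s_1s_2)$. Hence $(s_1+s_2)F_0$, $(s_1+s_2)(s_1s_2-k_2)$ and $s_1+s_2$ take the values
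\[-2k_1\alpha\cQ'(\alpha^2),\qquad2\alpha(\alpha^2-2k_1-k_2)=2\alpha(\sqrt2\,k+k_2)\qquad\text{and}\qquad2\alpha.\]
As $\beta_1+\kappa\beta_0=\sqrt q\,(1-t)(3-t)/(2(2-t)^2)$, we find that $F_1[\psi]/\psi\approx2\sqrt2\,k\alpha\Lambda$, where
\begin{equation}\label{eq:Lambda}
\Lambda:=4\kappa k_1+\sqrt q\,\beta_0\bigg(\frac{\sqrt2\,k_2}k-\frac{(1-t)(3-t)}{(2-t)^2}\Big(2+\frac{\sqrt2\,k_2}k\Big)\bigg).
\end{equation}
Here $k_2/k=(1-t)^2/(3-t)$, $Lk_1=(1-t)^2(1+t)/(2-t)$ and $L\sqrt q\,\beta_0=t(1-t)^2/(2-t)$, so $L\Lambda$ has the properties stated after~\eqref{eq:alphas}. Finally,
\[\frac1{2\sqrt2}-\frac3{32(2+\sqrt2)}=\frac{19\sqrt2-6}{64}\qquad\text{and}\qquad\frac{4+3\sqrt2}{2\sqrt2}=\frac32+\sqrt2.\]
So, by the definition of $\alpha_2$, the right-hand side of~\eqref{eq:F0psi} equals $-2\sqrt2\,k\alpha\Lambda$, as required.
\end{proof}

\subsection{The supersolution}

\begin{proof}[Proof of Lemma~\ref{lem:key:super}]
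We choose a small constant $\eta>0$, and then $M$ large in terms of $\eta$. Until the last paragraph of the proof, implicit constants do not depend on $M$. Before Case~3 they do not depend on $\eta$ either.

Write $\psi_+=e^{W+H}$ and $\hat\alpha:=\alpha+\vartheta$. Then $L\hat\alpha\asymp N+MN^{-1/8}\gtrsim N+M^{8/9}$. The derivatives of $\log(\Gamma+N^{-5/8})$ of order $l\ge1$ are $O((1+N)^{4l/5}L^{-l})$. Indeed, this is clear if $N=O(1)$. Otherwise $\sqrt\omega\asymp N^{3/4}/L$, and the derivatives of $\Gamma$ are $\tO(\omega^{l/2}\Gamma)$ where $|\xi|\le\log N$, and $O(\omega^{l/2}N^{-10})$ elsewhere. Since $(1+N)^{4/5}/L\lesssim M^{-1/6}\hat\alpha$, it follows that, everywhere,
\begin{equation}\label{eq:H}
H_a,H_b=-\big(1+O(\eta)\big)\hat\alpha,\qquad\text{and}\qquad\partial^lH=O(\eta\hat\alpha^l)\quad\text{for }l\ge2,
\end{equation}
where $\partial^l$ denotes any derivative of order $l$. Put
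\[\nu_i:=V_i+\hat\alpha,\qquad\sigma_i:=\min\{\nu_i,1\}\qquad(i=1,2),\]
evaluated at $(a,b)$, so that $\nu_1\le\nu_2$. Restricting the integrals in~\eqref{eq:V} to $[y,y+qL_b/2]$, we see that
\begin{equation}\label{eq:Vfar}
V_1\gtrsim\gamma\quad\text{and}\quad V_2\gtrsim\gamma(a-b)/L_b\qquad\text{if }a-b\ge L_b.
\end{equation}
If instead $a-b<L_b$, then $L_b\asymp L$, $\gamma/L_b\asymp\alpha^2$ and $V_1\asymp Uw^2$. In the first two cases below we will prove that
\begin{equation}\label{eq:far}
\cL\psi_+\gtrsim\sigma_1^4\,\psi_+.
\end{equation}

\medskip\noindent\textbf{Case 1:} $b\le\eta^{-2}$.\medskip

At each point of the box, by~\eqref{eq:H} and since $g$ is decreasing, both first derivatives of $\log\tilde\psi_+$ are at most $-\min\{V_1,V_2\}-\hat\alpha/2$, evaluated at that point. If $a\ge a_0$, for a large constant $a_0=a_0(\eta)$, then $\min\{V_1,V_2\}$ is as large as we like, by~\eqref{eq:V} and since $g''(\zeta)\asymp\zeta^{-2}$ for $\zeta\le1$. If $a<a_0$, then $\hat\alpha\gtrsim M/a_0^2$ is as large as we like. The operator in~\eqref{eq:L} has bounded coefficients and constant term $1$, so $\cL\psi_+\ge\psi_+/2$.

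\medskip\noindent\textbf{Case 2:} $b>\eta^{-2}$, and either $a-b\ge L_b$ or $\nu_1\ge\alpha/\eta$.\medskip

Note that $L_b\gtrsim\eta^{-2}$. We claim that
\begin{equation}\label{eq:small}
1/L_b\lesssim\eta\sigma_1\qquad\text{and}\qquad\gamma/L_b\lesssim\eta\sigma_1^2.
\end{equation}
If $a-b\ge L_b$ and $y\le1$, then $\sigma_1\gtrsim1$ by~\eqref{eq:Vfar}. Otherwise $L_b\asymp L$, and so $L_b\sigma_1\gtrsim\min\{L_b,M^{8/9}\}$. This proves the first bound. If $a-b\ge L_b$, the second follows from the first and~\eqref{eq:Vfar}. If not, it holds since $\gamma/L_b\asymp\alpha^2\lesssim\min\{\eta^2\nu_1^2,1/L_b\}$.

By~\eqref{eq:W2} and~\eqref{eq:Vfar}, and since $(1+(a-b)/L(a))e^{-2x}\lesssim\gamma$, the derivatives of $W$ of order $l\ge2$ are $O(\gamma L_b^{1-l})$ on the box, except that $\partial_b^lW=O((\gamma+V_2)L_b^{1-l})$. Write
\[\tilde\psi_+(i,j)=\psi_+(a,b)\exp\big(-i\nu_1-j\nu_2+\Xi(i,j)\big).\]
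Then $\Xi(0,0)=0$, and by~\eqref{eq:H} and~\eqref{eq:small} we have $\partial_i^l\partial_j^{l'}\Xi=O(\eta\nu_1^l\nu_2^{l'})$ on the box whenever $l+l'\ge1$. In particular $|\Xi|\lesssim\eta(i\nu_1+j\nu_2)$. So the function $J:=e^{-i\nu_1-j\nu_2}(e^\Xi-1)$ satisfies $\partial_i^l\partial_j^{l'}J=O(\eta\nu_1^l\nu_2^{l'})$ for all $l,l'\ge0$. We bound differences by derivatives in a variable whose $\nu$ is at most $1$, and by the supremum in any other. This gives $\nabla_1^l\nabla_2^{l'}J(0,0)=O(\eta\sigma_1^l\sigma_2^{l'})$.

By~\eqref{eq:small} we have $L_b^{-1}(1+\gamma/\sigma_1)^2\lesssim\eta$. So, by~\eqref{eq:term}, the contributions of $J$ and of the terms with $\cB\ne\emptyset$ are both small:
\[\cL\psi_+/\psi_+=X_0^y(e^{-\nu_1})^2X_0^x(e^{-\nu_2})^2+O(\eta\sigma_1^2\sigma_2^2).\]
Since $X_0^\zeta(e^{-\nu_i})\ge1-e^{-\nu_i}\ge\sigma_i/2$, this proves~\eqref{eq:far} if $\eta$ is small enough.

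\medskip\noindent\textbf{Case 3:} $a-b<L_b$ and $\nu_1<\alpha/\eta$.\medskip

Now $\vartheta\lesssim\alpha$, so $N^{9/8}\gtrsim M$ is as large as we like. Also $Uw^2\lesssim\alpha$, so $w=O(LN^{-1/2})$. We apply Lemma~\ref{lem:cont} to the two summands of $\psi_+$ separately, using the fact that $\cQ((\alpha+\zeta)^2)\gtrsim\alpha^3\zeta$ for $\zeta\ge0$.

First let $f=\Psi DN^{-5/8}$. In~\eqref{eq:F0} we have $s_1,s_2=\alpha+\vartheta+Uw^2+O(\alpha\eps^2)$ and $\hat k=k+O(\alpha^2\eps^2)$, and the terms after the first three are $O(\alpha^4\eps^2)$. Hence
\[\frac{\cL f}{c_0f}=\cQ\big((\alpha+\vartheta+Uw^2)^2\big)+O(\alpha^4\eps^2)\ge\alpha^4\eps^2(c\xi^2-C).\]

Next let $f=\psi D$. If $\xi>\frac12\log N$, then $|\cL f|\lesssim\alpha^4N^{-10}\Psi D$, as in the proof of Lemma~\ref{lem:key:approx}. Otherwise, recall that $(F_0[f]+F_1[f])/f$ is a polynomial in the derivatives of $\log\tilde f$, and that its value for $\psi$ is $\tO(\alpha^4\eps^5)$. The factor $D$ adds $\vartheta$ to $s_1$ and $s_2$, and changes each derivative of order $l\ge2$ by $O(\vartheta L^{1-l})$. For $\psi$ we had $s_1,s_2=\alpha+\tO(\alpha\eps)$ and $\hat k=k+\tO(\alpha^2\eps)$, and the other derivatives in~\eqref{eq:F0} were $\tO(\alpha^l\eps)$. Therefore
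\[\frac{\cL f}{c_0f}=\cQ\big((\alpha+\vartheta)^2\big)+\tO\big(\alpha^3\vartheta\eps+\alpha^4\eps^5\big)\gtrsim\alpha^3\vartheta\asymp M\alpha^4N^{-9/8}.\]
Adding the two estimates, we obtain
\begin{equation}\label{eq:near}
\cL\psi_+\ge\alpha^4N^{-9/8}\Psi D\Big(cMe^{-\xi^2/2}\mathbf 1_{\{\xi\le\frac12\log N\}}+c\xi^2-C\Big)\ge\alpha^4N^{-9/8}\Psi D
\end{equation}
if $M$ is large enough.

\medskip
Thus $\cL\psi_+\ge0$ in every case. If $m\le m_*$, then $D\gtrsim1$, $N\gtrsim1$ and $\sigma_1\gtrsim\alpha$, so~$(a)$ follows from~\eqref{eq:far} and~\eqref{eq:near}. If also $m\ge m_*-2/q$, then $N$ is at most an absolute constant, so Case~3 does not occur. Moreover $\sigma_1\gtrsim\gamma$, by~\eqref{eq:Vfar} if $a-b\ge L_b$, and because $\gamma\asymp q\asymp\alpha$ otherwise. So~$(b)$ follows from~\eqref{eq:far}.
\end{proof}

\end{document}
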